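\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pb}{\overline{\mathbb{P}}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title[Strict convexity for the planar contact process]{Strict convexity of the asymptotic shape\\ of the planar contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}
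\subjclass[2020]{60K35, 82B43}
\keywords{contact process, aging, asymptotic shape, strict convexity, fluctuations}

\begin{document}

\begin{abstract}
We prove that the asymptotic shape of the contact process on $\Z^2$ is strictly convex throughout the supercritical phase. The result holds for the contact process with aging, hence also for Krone's two-stage process. The main step is a polynomial lower bound on the fluctuations of the front, valid in every direction: with probability at least $1/n$, the process overshoots a given supporting line of its shape by a power of $n$ before time $n$.
\end{abstract}
\maketitle

\section{Introduction}

In the \emph{contact process} of Harris~\cite{Har74}, the living sites of $\Z^d$ die at rate $1$ and colonize each neighbor at rate $\lambda$. When the population survives, the set of sites it has reached, divided by time, converges to the unit ball $B_\mu$ of a norm. This shape theorem is due to Durrett and Griffeath~\cite{DG82} for large $\lambda$, and to Bezuidenhout and Grimmett~\cite{BG90} and Durrett~\cite{Dur91} for every supercritical $\lambda$. Garet and Marchand~\cite{GM12} gave a proof based on essential hitting times. Deshayes~\cite{Des14} extended it to the \emph{contact process with aging}, where fertility increases with age. This family contains the classical process and the two-stage process of Krone~\cite{Kro99}.

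These theorems say that $B_\mu$ is convex and symmetric. The first question they leave open is whether its boundary can contain a segment. In related models it can: Durrett and Liggett~\cite{DL81} found flat edges for a growth model in discrete time, and H\"aggstr\"om and Meester~\cite{HM95} showed that any symmetric convex body is the shape of some stationary first-passage percolation. For independent continuous passage times, strict convexity is an old conjecture (see~\cite{ADH17}). A recent preprint~\cite{Ope26} establishes it for exponential passage times on $\Z^2$, that is, for Richardson's model, which is the contact process without deaths. To our knowledge it was not known for the contact process at any finite $\lambda$. Deaths change the problem, because there are no longer static passage times: a fast route is open at one particular time, and can be missed by a population that arrives too early as well as too late.

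We prove that in dimension two the shape has no flat edge, for the contact process with aging and for all parameters at which it survives. We do not use the results of~\cite{Ope26}. Let $\ell=1$ be a supporting line of $B_\mu$, and call $\ell(x)-t$ the \emph{lead} of the space-time point $(x,t)$. The proof has two parts.
\begin{itemize}
\item We first show that the process can take a polynomial lead with polynomial probability (Section~\ref{Sover}). If it could not, some path would travel for a time $n$ with an almost constant lead. Slowing down all the clocks destroys such paths, so they have many pivotal points. A variance bound then shows that travelling without losing any lead is only slightly improbable. By nesting restarts, we turn this into a procedure that doubles the lead in a bounded number of scales.
\item We then show that a flat edge is incompatible with polynomial fluctuations (Section~\ref{Sconvex}). Paths aiming at an endpoint of the edge stay in thin corridors. Many independent corridors can be reached at little cost, because the edge is flat. Choosing among them, the process reaches the interior directions with a delay smaller than its own typical delay.
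\end{itemize}

Several ingredients have a history. Counting coarse-grained paths in order to compare a finite scale with the limit is an idea of Alexander~\cite{Ale97}. Bounding pivotal points by the square root of an explored volume goes back to Aizenman, Kesten and Newman~\cite{AKN87}. Newman and Piza~\cite{NP95} obtained polynomial fluctuations for planar first-passage percolation in directions of curvature, which excludes the directions that matter here. Restarts come from~\cite{DG82}. Scales at which a connection probability varies slowly are also used by Feng~\cite{Fen26}, for critical percolation.

\section{Model and results}\label{Smodel}

\subsection{Graphical construction}
Fix $\gamma>0$ and a non-decreasing sequence $(\lambda_i)_{i\ge1}$ of non-negative numbers with a finite limit $\lambda_\infty$. A living site dies at rate $1$ and grows one unit older at rate $\gamma$. At age $i$, it gives birth at rate $\lambda_i$ on each dead neighbor, and the newborn has age $1$. A constant sequence gives the classical contact process.

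We use independent Poisson processes of \emph{marks} on $\Z^2\times\R$. Each site carries deaths at rate $1$ and maturations at rate $\gamma$. Each edge carries arrows at rate $\lambda_\infty$, with independent labels uniform on $[0,\lambda_\infty]$. An arrow on $\{x,y\}$ at time $t$ has two \emph{ends}, $(x,t)$ and $(y,t)$.

A \emph{trail} moves up the time lines without meeting a death, and jumps across arrows in either direction. Each of its arrows, except the first, must have a label at most $\lambda_{1+j}$, where $j$ is the number of maturations met since the previous arrow. A trail is an \emph{open path} if its first arrow obeys the same rule, with $j$ counted from the starting point. The end at which a trail arrives is the \emph{head} of the arrow. We shall use three immediate facts:
\begin{itemize}
\item a piece of a trail is a trail;
\item the part of a trail that follows one of its heads is an open path;
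\item a concatenation of open paths is an open path.
\end{itemize}

The process started from the origin at age $1$ has, at time $t$, the set of living sites
\[A_t=\{x:\text{ an open path joins }(0,0)\text{ to }(x,t)\}.\]
We set $H_t=\bigcup_{s\le t}A_s$, $t(x)=\inf\{t:x\in A_t\}$ and $\tau=\inf\{t:A_t=\emptyset\}$. We always assume that $\rho=\P(\tau=\infty)>0$, and we write $\Pb=\P(\,\cdot\mid\tau=\infty)$.

\subsection{Notation}
We write $\|\cdot\|$ for the supremum norm, $B_r=\{x\in\Z^2:\|x\|\le r\}$, and $[y]$ for a site nearest to $y\in\R^2$. The positive constants $c,C$ may change from line to line. They depend only on the parameters and on the linear forms under consideration. The $\sigma$-field $\F_t$ is generated by the marks up to time $t$. An event $E$ \emph{occurs from} the point $z$ if the marks strictly later than $z$, translated by $-z$, belong to $E$.

We use the Mecke formula and Russo's formula for Poisson processes~\cite{LP17}. We also use the strong Markov property in both directions of time, the reversed one in the following form.
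\begin{itemize}
\item[(R)] Consider a property of points $z$ that depends only on the marks strictly later than $z$. Let $z^*$ be the latest arrow end having this property in a given bounded set, when there is one. Given $z^*$ and the later marks, the marks strictly earlier than $z^*$ are still Poisson.
\end{itemize}

\subsection{Known estimates}
The following results are proved in~\cite[Sections 5 to 8]{Des14}; see~\cite{GM12} for the classical process.
\begin{itemize}
\item[(D1)] There is $M$ such that $\P(H_t\not\subset B_{Mt})\le Ce^{-ct}$. Moreover $\P(t<\tau<\infty)\le Ce^{-ct}$.
\item[(D2)] Under $\Pb$, each $x\neq0$ is alive at a random time $\sigma(x)\ge t(x)$, its essential hitting time. The marks seen from $(x,\sigma(x))$ have law $\Pb$ and are independent of $\sigma(x)$. Furthermore,
\begin{gather*}
\Pb(\sigma(x)\ge C\|x\|+t)\le Ce^{-c\sqrt t},\qquad \Eb[\sigma(x)-t(x)]\le C\log(2+\|x\|),\\
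\Eb\sigma(x+y)\le\Eb\sigma(x)+\Eb\sigma(y)+C.
\end{gather*}
\item[(D3)] There is a norm $\mu$ on $\R^2$ such that $t(x)-\mu(x)=o(\|x\|)$ $\Pb$-almost surely, and $\Eb\sigma(kx)/k\to\mu(x)$ for every site $x$.
\end{itemize}
The function $\Eb\sigma+C$ is subadditive, hence at least $\mu$. Therefore
\begin{equation}\label{mean}
\Eb\, t(x)\ge\mu(x)-C\log(2+\|x\|).
\end{equation}

\subsection{Results and organization of the paper}
Let $B_\mu$ be the unit ball of $\mu$. Our main result is the following.

\begin{theorem}\label{main}
If the contact process with aging on $\Z^2$ survives with positive probability, then $B_\mu$ is strictly convex. In particular, this holds for the classical contact process on $\Z^2$ at every $\lambda>\lambda_c$.
\end{theorem}

By convex duality, the support function of $B_\mu$ is then continuously differentiable away from the origin. Another consequence is that the fastest lines of descent are straight.

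\begin{corollary}\label{straight}
Let $\eps>0$. With $\Pb$-probability tending to $1$ as $\|x\|\to\infty$, every open path from $(0,0)$ to $(x,t(x))$ stays within distance $\eps\|x\|$ of the segment $[0,x]$.
\end{corollary}

A linear form $\ell$ is \emph{supporting} if $\ell\le\mu$ and $\ell(e)=\mu(e)=1$ for some $e\in\R^2$. The \emph{lead} of a point is then
\[h(x,t)=\ell(x)-t.\]
The key to Theorem~\ref{main} is the next estimate, which requires no assumption on $B_\mu$. We have not tried to optimize the exponent.

\begin{theorem}\label{over}
Let $\ell$ be supporting and let $\chi=10^{-5}$. For all large $n$,
\[\P\big(\exists t\le n,\ \exists x\in A_t:\ \ell(x)\ge t+n^\chi\big)\ge\frac1n.\]
\end{theorem}

Section~\ref{Stools} gathers some tools. Theorem~\ref{over} is proved in Section~\ref{Sover}, and Theorem~\ref{main} and Corollary~\ref{straight} in Section~\ref{Sconvex}. Both of these sections use the dimension, and the paper makes no claim for $d\ge3$.

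\section{Restarts and coarse graining}\label{Stools}

\subsection{Restarts}

\begin{lemma}\label{windows}
Let $E$ depend only on the marks in a set $D\subset\Z^2\times[0,\infty)$. Let $u_1\le\dots\le u_j$ be stopping times, and let $y_i$ be an $\F_{u_i}$-measurable site for each $i$. Consider the event that all the $u_i$ are finite, that the sets $(y_i,u_i)+D$ are disjoint, and that $E$ occurs from none of the points $(y_i,u_i)$. Its probability is at most $(1-\P(E))^j$.
\end{lemma}
\begin{proof}
Condition on $\F_{u_j}$, which determines the $j$ sets. If they are disjoint, the marks that decide $E$ from $(y_j,u_j)$ are Poisson and independent of the marks in the other sets. Conclude by induction on $j$.
\end{proof}

\begin{lemma}\label{returns}
For all $s,t\ge0$:
\begin{enumerate}
\item[(i)] $\Pb(0\notin A_u\text{ for all }u\in[t,t+s])\le Ce^{-c\sqrt s}$;
\item[(ii)] with probability at least $c$, an open path staying in $B_{Mt}$ joins $(0,0)$ to $(0,t)$.
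\end{enumerate}
\end{lemma}
\begin{proof}
Go to a fixed neighbor of the origin at its essential hitting time, come back in the same way, and iterate. By (D2), under $\Pb$ the return times form a renewal process whose increments have a tail at most $Ce^{-c\sqrt s}$. The mean number of renewals in a unit interval is bounded. Summing over the position of the last renewal before $t$ gives (i).

By (i), there is $s_0$ such that, for $t\ge s_0$, the origin is alive at some time of $[t-s_0,t]$ with probability at least $\rho/2$. It then stays alive until $t$ with conditional probability at least $e^{-s_0}$. With (D1), this gives (ii) for large $t$. For bounded $t$, it is enough that no death occurs at the origin.
\end{proof}

\subsection{A speed limit}
We write $\Delta x$, $\Delta t$, $\Delta h$, and so on, for increments along a trail.

\begin{lemma}\label{speed}
Let $\eps,L>0$. The probability that some trail starting in $B_{Ln}\times[-Ln,Ln]$ satisfies $\Delta t\le Ln$ and $\mu(\Delta x)\ge\Delta t+\eps n$ tends to $0$ as $n\to\infty$.
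\end{lemma}
\begin{proof}
Cut such a trail at its first head. For large $n$, we obtain an arrow end in $B_{3Ln}\times[-3Ln,3Ln]$ from which an open path has $\Delta t\le Ln$ and $\mu(\Delta x)\ge\Delta t+\eps n/2$. This box is covered by boundedly many translates of
\[Q=B_{\delta n}\times[C'\delta n,(C'+1)\delta n].\]
It is thus enough to show that the probability $p_n$ of finding such an arrow end in $Q$ tends to $0$.

By (D2) and Lemma~\ref{returns}(ii), we can choose $C'$, independently of $\delta$, so that for large $n$ the point $(0,0)$ is joined to any given point of $Q$ with probability at least $c$. Then take $\delta$ small. By (R), with probability at least $cp_n$ there are $t\le(L+1)n$ and $x\in A_t$ with $\mu(x)\ge t+\eps n/4$. The probability of this last event tends to $0$, by (D3) on survival and because the cluster is bounded on extinction.
\end{proof}

\subsection{Steps of an optimal path}
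Let $\ell$ be supporting, with $\ell(e)=\mu(e)=1$, and let $v\ne0$ be a linear form with $v(e)=0$. Let $m,\eta,W>0$. We assume that $\ell$ varies by at most $\eta/10$ along an edge, and $v$ by at most $W/10$.

\begin{definition}
A \emph{step} is a trail stopped at the first time when one of the following conditions holds. The step is called
\begin{itemize}
\item a \emph{gain} if $\Delta h\ge\eta$,
\item a \emph{run} if $\Delta t=m$,
\item a \emph{swerve} if $\Delta v\le-W$,
\item a \emph{setback} if $\Delta h\le-5\eta$ or $\Delta v\ge5W$.
\end{itemize}
Gains, runs and swerves are said to be \emph{useful}.
\end{definition}

All along a step, we have $-6\eta\le\Delta h\le1.1\,\eta$ and $-1.1\,W\le\Delta v\le6W$.

\begin{lemma}\label{skeleton}
Let $\theta\in(0,1]$. With probability at least $c\theta^4$, where $c$ is an absolute constant, a useful step starts in
\[Q=\{|t|\le\theta m,\ |h|\le\theta\eta,\ |v|\le W\}.\]
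\end{lemma}
\begin{proof}
Let $p$ be this probability, and let $N\to\infty$. By (D3), on survival there is an open path from $(0,0)$ to the site $[Ne]$ with duration $N+o(N)$. Cut it into $j$ steps and an incomplete one, so that $j\ge N/(2m)$ for large $N$. The function $h/\eta-v/W$ changes by $o(N)$ along the path. It increases by at most $2.2$ on each piece, and decreases by at least $3.9$ on each setback. Hence, for large $N$, at least $j/2$ steps are useful.

Partition space-time into cells with sides $\theta m$, $\theta\eta$ and $W$ in the coordinates $(t,h,v)$. Translating a cell by minus one of its points maps it into $Q$. So a useful step starts in a given cell with probability at most $p$. There are at most $(C\theta^{-2})^j$ possibilities for the sequence of starting cells of the $j$ steps, and at most $2^j$ for the set of useful steps.

Fix these choices, and let $Q_1,Q_2,\dots$ be the starting cells of the useful steps. Set $u_0=-\infty$. Let $u_i$ be the infimum of the ending times of the useful steps that start in $Q_i$ at a time at least $u_{i-1}$. The existence of the path forces the first $\lceil j/2\rceil$ of these stopping times to be finite. By the strong Markov property, this has probability at most $p^{j/2}$. Therefore
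\[\rho-o(1)\le\sum_{j\ge N/(2m)}\big(2C\theta^{-2}\sqrt p\,\big)^j,\]
which forces $2C\theta^{-2}\sqrt p\ge1$.
\end{proof}

\section{Overshooting a supporting line}\label{Sover}

Fix $\ell$, $e$ and $v$ as above. For $g\in\R$, let
\[J_g=\{t\ge0:\ \exists x\in A_t,\ h(x,t)\ge g\}.\]
Throughout this section, $k$ is a large integer and
\[K=2^{100},\qquad n=K^k,\qquad \eta=2^k=n^{1/100}.\]
We shall prove that
\begin{equation}\label{goal}
\P\big(J_{n^{1/5000}}\cap[0,Cn]\ne\emptyset\big)\ge cn^{-3}.
\end{equation}
Theorem~\ref{over} for a given large integer follows, by applying \eqref{goal} to the largest power of $K$ below its fourth root.

\subsection{Travelling without loss}
\mbox{}\smallskip

\textbf{First step:} Either \eqref{goal} holds, or a crossing event has many pivotal marks.

Apply Lemma~\ref{skeleton} with $m=2n$, $\theta=1/4$ and $W=Ln$, where $L$ is so large that $|v(x)|\ge Ln$ implies $\mu(x)\ge3n$. Let $p_0>0$ be the resulting bound. By Lemma~\ref{speed}, the probability that a swerve starts in $Q$ tends to $0$. Set
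\[\cR=\{0\le t\le n,\ |h|\le8\eta,\ |v|\le8W\}.\]
Choose $L'$ so that $B_{L'n}\times[-n,n]$ contains $Q$ and $\cR$. Let $\cG$ be the event that a trail starting in this box has $\Delta t\le2n$ and $\Delta h\ge\eta$. Cutting this trail at its first head and using the Mecke formula, we get
\[\P(\cG)\le Cn^3\,\P(J_{\eta/2}\cap[0,2n]\ne\emptyset).\]
So \eqref{goal} holds if $\P(\cG)\ge p_0/4$. From now on, we assume that $\P(\cG)<p_0/4$.

Then a run starts in $Q$ with probability at least $p_0/2$. Such a run covers the time interval $[n/2,3n/2]$. Let $E$ be the event that a trail contained in $\cR$ joins time $0$ to time $n$. A translation by $-([ne/2],n/2)$ shows that $\P(E)\ge p_0/2$.

Let $\P_\alpha$ be the law obtained by multiplying the intensities of all the marks by $\alpha$. It is the image of $\P$ under a dilation of time. Put $\alpha_0=1-17\eta/n$. A crossing of $\cR$ has $\ell(\Delta x)\ge n-16\eta$. Under $\P_{\alpha_0}$, it corresponds to a trail of duration $n-17\eta$ under $\P$. Hence $\P_{\alpha_0}(E)\le\P(\cG)<p_0/4$.

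Call an arrow or a maturation \emph{pivotal} if $E$ occurs and fails when this mark is removed. The event $E$ is increasing in the arrows and maturations, and decreasing in the deaths. By Russo's formula, $\alpha\frac{d}{d\alpha}\P_\alpha(E)$ is at most the mean number of pivotal marks. So there is $\alpha\in[\alpha_0,1]$ such that
\begin{equation}\label{piv}
\E_\alpha[\text{number of pivotal marks}]\ge cn/\eta .
\end{equation}
We fix this $\alpha$. Since $\alpha\le1$, undoing the dilation decreases times and increases leads. It is thus enough to prove \eqref{goal} under $\P_\alpha$.

\medskip
\textbf{Second step:} From most heads of a crossing, the lead is recovered at many later times.

We measure the size of a bounded set $J\subset\R$ by
\[\cH(J)=\inf\Big\{\sum_i\sqrt{|I_i|}:\ \text{the }I_i\text{ are closed intervals of length at least }1\text{ covering }J\Big\}.\]
A scale $j\in\{1,\dots,k\}$ is \emph{rich} if $\cH(J_{-1}\cap[0,K^j])\ge K^{j/2-1}$, and \emph{poor} otherwise. By translation, every space-time point has its own set of poor scales, which depends only on the later marks.

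\begin{lemma}\label{count}
Suppose that a trail in $\cR$ uses at most $\Lambda$ arrows in each time interval of length $1$. Then at most $17\Lambda\eta^2n^{3/4}$ of its heads have $k/2$ or more poor scales.
\end{lemma}
\begin{proof}
Fix $U\subset\{1,\dots,k\}$ and an integer $b$. Select the heads whose set of poor scales is $U$ and whose lead lies in $[b,b+1)$. There are at most $17\eta^2$ relevant pairs $(U,b)$. Let $f(j)$ be the largest number of selected heads in a closed time interval of length $K^j$, and let $u(j)=|U\cap[1,j]|$. It is enough to prove that
\begin{equation}\label{ind}
f(j)\le\Lambda K^{j-u(j)/2},\qquad 0\le j\le k.
\end{equation}

This is clear for $j=0$. If $j\notin U$, it follows from $f(j)\le Kf(j-1)$. Let $j\in U$, and let $z$ be the earliest selected head in an interval of length $K^j$. Every later selected head is joined to $z$ by an open path, and its lead exceeds $h(z)-1$. So the times of the selected heads of the interval, measured from $z$, belong to the set $J_{-1}\cap[0,K^j]$ seen from $z$. Since $j$ is poor for $z$, they are covered by intervals whose lengths $l\ge1$ satisfy $\sum\sqrt l<K^{j/2-1}$.

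Each length lies in some $[K^i,K^{i+1})$ with $i<j$. By the induction hypothesis, the number of selected heads in the corresponding interval is at most
\[2lK^{-i}f(i)\le2\sqrt{Kl}\;\Lambda K^{(i-u(i))/2}\le2\sqrt{Kl}\;\Lambda K^{(j-u(j))/2},\]
because $i-u(i)$ is non-decreasing. Summing gives $f(j)\le2K^{-1/2}\Lambda K^{j-u(j)/2}$, hence \eqref{ind}.
\end{proof}

\textbf{Third step:} Having many rich scales is only slightly improbable.

\begin{lemma}\label{lossless}
There is $U\subset\{1,\dots,k\}$ with $|U|<k/2$ such that
\[\P_\alpha(\text{every scale outside }U\text{ is rich})\ge n^{-1/16}.\]
\end{lemma}
\begin{proof}
Let $\cA_U$ be the event in the statement. On $E$, fix a crossing. Every pivotal mark lies on it. Apart from its last arrow, every pivotal mark is followed by an arrow of the crossing, and we call the first such arrow its \emph{successor}.

Let $\Lambda$ be the largest number of arrows used in a unit time interval by a trail in $\cR$. Let $\Lambda'$ be the largest number of maturations on a vertical segment of $\cR$ without deaths. By a union bound, both have tails at most $Cn^3e^{-cj}$. An arrow is the successor of at most $\Lambda'+1$ pivotal marks. By Lemma~\ref{count}, the pivotal marks whose successor has a head with $k/2$ or more poor scales therefore number at most $Cn^{0.77}\log^2n$ on average. This is negligible in \eqref{piv}.

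Consider an arrow or a maturation at time $t$. Call it \emph{$U$-promising} if, for its site $x$ (or one of its two sites), some arrow at $x$ between time $t$ and the next death at $x$ has its other end at a point from which $\cA_U$ occurs. This property depends only on the marks after time $t$. By the Mecke formula, its probability is at most $8\lambda_\infty\P_\alpha(\cA_U)$. There are only $2^k=\eta$ sets $U$. Hence, for some $U$ with $|U|<k/2$,
\begin{equation}\label{prom}
\E_\alpha[\text{number of $U$-promising pivotal marks}]\ge cn/\eta^2.
\end{equation}

Let $\omega$ be the process of arrows and maturations in $\cR$, and let $\nu$ be its intensity. Its total mass is at most $Cn^2\eta$; this is where the dimension enters. Let $\phi(z)$ indicate that a mark at $z$ would be $U$-promising, and set
\[X=\sum_{z\in\omega}\phi(z)-\int\phi\,d\nu.\]
The function $\phi$ is predictable for the filtration in reversed time. The It\^o isometry thus gives
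\[\E_\alpha X^2=\E_\alpha\int\phi\,d\nu\le Cn^2\eta\,\P_\alpha(\cA_U).\]
On the other hand, the Mecke formula gives
\[\E_\alpha[\mathbf 1_EX]=\int\E_\alpha\big[(\mathbf 1_E(\omega+\delta_z)-\mathbf 1_E(\omega))\,\phi(z)\big]\,\nu(dz),\]
and a second application shows that this is the left-hand side of \eqref{prom}. By the Cauchy--Schwarz inequality, $\P_\alpha(\cA_U)\ge c\eta^{-5}=cn^{-1/20}$.
\end{proof}

\subsection{Doubling the lead}
\mbox{}\smallskip

\textbf{Fourth step:} We define trials and explain how to nest them.

\begin{definition}
Let $g\in\R$ and $r\ge1$. A \emph{trial of type $(g,r)$} consists of a finite stopping time $T\ge1$ and an event $S\in\F_T$ of positive probability, both determined by the marks at positive times, such that
\[\cH(J_g\cap[0,T])\ge\sqrt r\quad\text{on }S.\]
The trial \emph{succeeds} if $S$ occurs. Its \emph{price} is $\Pi=\E_\alpha\sqrt T\big/\big(\P_\alpha(S)\sqrt r\,\big)$.
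\end{definition}

Note that $T\ge r$ on $S$, since $[0,T]$ is an admissible cover.

\begin{lemma}\label{nest}
Let $(T,S)$ and $(T',S')$ be trials of types $(g,r)$ and $(g',r')$, with finite prices $\Pi$ and $\Pi'$. If $r\le r'$, there is a trial of type $(g+g',r')$ whose price is at most
\begin{equation}\label{price}
\Pi'+\Pi\,\frac{\E_\alpha\sqrt{T'\wedge r}}{\P_\alpha(S')\sqrt{r'}}.
\end{equation}
\end{lemma}
\begin{proof}
Run the first trial. Meanwhile, launch copies of the second trial one after another, as follows. Let $t_1=\inf J_g$. If $t_i\le T$ and no copy has succeeded yet, choose in a fixed way a site $y_i\in A_{t_i}$ with $h(y_i,t_i)\ge g$, and launch the second trial from $(y_i,t_i)$. Let $T'_i$ be its duration, and put $t_{i+1}=\inf(J_g\cap[t_i+T'_i,\infty))$. Let $N$ be the number of copies launched.

The new trial stops at the time $T''$ when the first trial and all the launched copies are over. It succeeds if one of the copies does; call this event $S''$. Open paths concatenate and leads add up, so it has type $(g+g',r')$.

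The launch of the $i$-th copy is decided at the stopping time $t_i$, and at most one copy succeeds. The strong Markov property therefore gives
\[\P_\alpha(S'')=\E_\alpha N\cdot\P_\alpha(S'),\qquad
\E_\alpha\sqrt{T''}\le\E_\alpha\sqrt T+\E_\alpha N\cdot\E_\alpha\sqrt{T'}.\]
Suppose that $S$ occurs. If a copy succeeds, its duration is at least $r'\ge r$. If none does, the intervals $[t_i,t_i+T'_i]$, $i\le N$, cover $J_g\cap[0,T]$. In both cases $\sum_{i\le N}\sqrt{T'_i\wedge r}\ge\sqrt r$. Hence
\[\E_\alpha N\cdot\E_\alpha\sqrt{T'\wedge r}\ge\P_\alpha(S)\sqrt r.\]
The three relations together give \eqref{price}.
\end{proof}

\textbf{Fifth step:} Lemma~\ref{lossless} provides cheap trials at many scales.

Let $U$ be given by Lemma~\ref{lossless}. Let $S_j$ be the event that all the scales in $\{1,\dots,j\}\setminus U$ are rich, and set $\pi_j=\P_\alpha(S_j)$, with $\pi_0=1$. Say that $j\ge1$ is a \emph{record} if
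\[\pi_iK^{i/4}\le\pi_jK^{j/4}\quad\text{for all }0\le i\le j.\]
The running maximum of $\pi_jK^{j/4}$ starts from $1$ and ends above $K^{3k/16}$. It increases only at records, and by a factor at most $K^{1/4}$ each time. So there are at least $3k/4$ records, and at least $k/4$ of them lie outside $U$.

Let $j\ge2$ be a record outside $U$. Let $T_j=K^i$, where $i$ is the first poor scale in $\{1,\dots,j\}\setminus U$, and let $T_j=K^j$ if there is none. Then $(T_j,S_j)$ is a trial of type $(-1,K^{j-2})$. For $1\le i\le j$,
\[\E_\alpha\sqrt{T_j\wedge K^i}\le\sum_{l=1}^iK^{l/2}\pi_{l-1}\le2\pi_jK^{(i+j+1)/4}.\]
With $C_0=2K^{5/4}$, this reads
\begin{equation}\label{cheap}
\frac{\E_\alpha\sqrt{T_j\wedge K^i}}{\P_\alpha(S_j)\sqrt{K^{j-2}}}\le C_0K^{-(j-i)/4}.
\end{equation}
In particular, the price of $(T_j,S_j)$ is at most $C_0$.

\medskip
\textbf{Sixth step:} We iterate.

Suppose that we have a trial of type $(g,K^{i-2})$ and price at most $2C_0$. Nesting it with itself gives a trial of type $(2g,K^{i-2})$ and price at most $2C_0+4C_0^2\le6C_0^2$. Let $j\ge i+12$ be a record outside $U$, and apply Lemma~\ref{nest} again, with $(T_j,S_j)$ as second trial. By \eqref{cheap}, we obtain a trial of type $(2g-1,K^{j-2})$ and price at most
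\[C_0+6C_0^3K^{-3}\le2C_0.\]

To start the iteration, take $T=1$ and $S=\{J_3\cap[0,1]\neq\emptyset\}$. This trial has type $(3,1)$, and its price is bounded uniformly in $\alpha\in[1/2,1]$. Nest it with $(T_j,S_j)$, where $j$ is the first record outside $U$ above a large enough constant. By \eqref{cheap}, the result has type $(2,K^{j-2})$ and price at most $2C_0$.

Using every twelfth record outside $U$, we can apply the map $g\mapsto2g-1$ at least $k/50$ times. We end with a trial $(T,S)$ of type $(g,r)$ and price at most $2C_0$, where
\[g\ge2^{k/50}=n^{1/5000}\quad\text{and}\quad r\le n.\]
Since $T\ge1$, we have $\P_\alpha(S)\ge1/(2C_0\sqrt n)$. By Markov's inequality, $\P_\alpha(T>16C_0^2r)\le\P_\alpha(S)/2$. Hence $J_g$ meets $[0,16C_0^2n]$ with $\P_\alpha$-probability at least $1/(4C_0\sqrt n)$. This proves \eqref{goal}, and Theorem~\ref{over}.\qed

\section{Strict convexity}\label{Sconvex}

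We argue by contradiction. Suppose that $\ell$ is supporting and that the face $\{\ell=\mu=1\}$ is a segment $[e_1,e_2]$ with $e_1\ne e_2$. Write $x=u_1(x)e_1+u_2(x)e_2$, so that $\ell=u_1+u_2$. Then $\mu(x)=\ell(x)$ if both coordinates of $x$ are non-negative, and
\begin{equation}\label{extreme}
\mu(x)>\ell(x)\quad\text{if }u_1(x)<0\text{ or }u_2(x)<0.
\end{equation}

\subsection{The typical delay in the flat cone}
Set
\[\cC=\{x\in\Z^2:\ u_1(x)\ge\ell(x)/4\ge0,\ u_2(x)\ge\ell(x)/4\}.\]
Let $\cL(x,s)$ be the event that an open path contained in $\{|h|\le s\}$ joins $(0,0)$ to the site $x$, at some time. For $w\ge1$, let $a(w)$ be the least integer $s\ge1$ such that
\[\P(\cL(x,s))\ge\rho/2\quad\text{for all }x\in\cC\text{ with }\ell(x)\le w.\]
It is finite by (D2), and non-decreasing in $w$.

\begin{lemma}\label{delay}\mbox{}
\begin{enumerate}
\item[(i)] $a(n)=o(n)$.
\item[(ii)] For every site $x$, every $s\ge1$ and every integer $j\ge1$,
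\[\Pb\big(\cL(x,Cjs)^c\big)\le\rho^{-1}\big(1-\P(\cL(x,s))\big)^j+Cje^{-c\sqrt s}.\]
\item[(iii)] Let $w$ be large, let $x\in\cC$ with $\ell(x)\le w$, and let $a(w)\le s\le w$. With probability at least $c$, an open path staying in $B_{Cw}$ and in $\{|h|\le Cs\}$ joins $(0,0)$ to the point $(x,\ell(x)+s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\eps>0$. By (D3), with probability $\rho-o(1)$ every $x\in\cC$ with $\ell(x)\le n$ is reached by time $\ell(x)+\eps n$. By (D1) and Lemma~\ref{speed}, with probability $1-o(1)$ no piece of the paths used has $\Delta h\ge\eps n$. These paths then stay in $\{|h|\le2\eps n\}$.

(ii) Let $r_i$ be the first time after $4is$ at which the origin is alive. By Lemma~\ref{returns}(i) and (D1), outside an event of $\Pb$-probability $Cje^{-c\sqrt s}$, we have $r_i\le4is+s$ for all $i\le j$, and $H_{5js}\subset B_{5Mjs}$. The slabs $(0,r_i)+\{|h|\le s\}$ are then disjoint. If $\cL(x,s)$ occurs from one of the points $(0,r_i)$, then $\cL(x,Cjs)$ occurs. We conclude with Lemma~\ref{windows}.

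(iii) Stop at the first time when an open path from $(0,0)$ contained in $\{|h|\le s\}$ reaches $x$. With probability at least $\rho/2$ this time is finite, and it then lies within $s$ of $\ell(x)$. Apply Lemma~\ref{returns}(ii) to wait at $x$ for the remaining time, which is at most $2s$. By (D1), the probability of leaving $B_{Cw}$ is negligible.
\end{proof}

\subsection{Accessible gains are small}
The next proposition says that a gain of lead cannot be much larger than the cost of reaching enough independent places at which to attempt it.

\begin{proposition}\label{nogain}
Let $n$ be large, $0<g\le s\le n$, and $z\in D\subset B_n$. Suppose that, with probability at least $p$, an open path from $(0,0)$ staying in $D$ and in $\{|h|\le s\}$ reaches $z$ with a lead at least $g$. Let $N$ be an integer with $\max(2,p^{-2})\le N\le n$. Let $y\in\cC$ satisfy $\ell(Ny)\le n$, and assume that the sets $iy+D+B_{M\log^3n}$, $1\le i\le N$, are disjoint. Then
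\[g\le C\big(b\log N+s/N\big),\qquad\text{where }b=\max\big(a(\ell(Ny)),\log^3n\big).\]
\end{proposition}
\begin{proof}
Set $x=z+(N+1)y$ and $Y=t(x)-\ell(x)$. We shall bound $\Eb Y$ from above and compare with \eqref{mean}. Note that $e^{-c\sqrt b}$ is smaller than any power of $1/n$.

Apply Lemma~\ref{delay}(ii) with $j$ of order $\log N$. There is $b'\le Cb\log N$ such that
\begin{equation}\label{access}
\Pb\big(t(iy)>\ell(iy)+b'\big)\le CN^{-9},\qquad1\le i\le N.
\end{equation}
Let $E$ be the event that the path in the hypothesis exists and that, from its first possible time of arrival at $z$, an open path lasts for a time $\log^3n$ inside $z+B_{M\log^3n}$. By (D1) and the strong Markov property, $\P(E)\ge p\rho/2$. We attempt $E$ from each of the points $(iy,t(iy))$. By Lemma~\ref{windows}, applied to the hitting times in increasing order, the probability that all the sites $iy$ are hit and that all the attempts fail is at most $(1-p\rho/2)^N\le CN^{-8}$.

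For each $i$, restart the process from the site $iy+z$ at the arrival time of the $i$-th attempt, which is a stopping time. We have $x-(iy+z)=(N+1-i)y$. By (D1) and \eqref{access}, the probability that the restarted process lives for a time $\log^3n$, but does not reach $x$ within a time $\ell((N+1-i)y)+b'$, is at most $CN^{-9}$. Summing over $i$, we get
\begin{equation}\label{likely}
\Pb(Y>2b'-g)\le CN^{-8}.
\end{equation}

It remains to control $Y$ on the exceptional event. Going to $y$, then to $y+z$, then to $x$, and using the strong Markov property, we see that $\P(\cL(x,s+2b))\ge p\rho^2/4$. Apply Lemma~\ref{delay}(ii) for $j\le n^2$, and the tail bound of (D2) for larger values of $Y$. This gives
\[\big(\Eb[(Y^+)^2]\big)^{1/2}\le C(s+b)/p\le C(s+b)\sqrt N.\]
With \eqref{likely}, the Cauchy--Schwarz inequality and $g\le s$, we obtain
\[\Eb Y\le2b'-g+C(s+b)N^{-3}.\]
Since $\mu\ge\ell$, \eqref{mean} gives $\Eb Y\ge-C\log n$. The proposition follows.
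\end{proof}

\begin{corollary}\label{scales}
There is $\kappa>0$ such that infinitely many integers $n$ satisfy
\begin{equation}\label{regular}
a(n)\ge n^\kappa\qquad\text{and}\qquad a(w)\le(2w/n)^\kappa a(n)\quad\text{for }1\le w\le n.
\end{equation}
\end{corollary}
\begin{proof}
By Theorem~\ref{over} and (D1), for large $n$ there is $z\in B_{Mn}$ which is reached with a lead at least $n^\chi$, by an open path staying in $B_{Mn}$ and in $\{|h|\le Cn\}$, with probability at least $n^{-4}$. Apply Proposition~\ref{nogain} at size $n^{10}$, with $N=n^8$ and $y=[Ln(e_1+e_2)]$ for a large constant $L$. We get
\[n^\chi\le C\big(a(n^{10})+\log^3n\big)\log n.\]
So $a(n)/n^\kappa$ is unbounded for $\kappa=\chi/20$. The large integers at which this ratio attains its running maximum satisfy \eqref{regular}.
\end{proof}

\subsection{Moving towards an endpoint of the edge}
We now show that, at the scales \eqref{regular}, the extreme directions can be followed at a cost much smaller than $a(n)$.

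\begin{proposition}\label{corridor}
There are constants $c_1,C_1>0$ with the following property. Let $\delta\in(0,1)$, let $\theta>0$ be small enough in terms of $\delta$, and let $n$ satisfy \eqref{regular} and be large enough in terms of $\delta$ and $\theta$. Then, for all $m\in[\theta n,n]$ and $i\in\{1,2\}$,
\[\P\Big(\cL\big([me_i+40\theta n(e_1+e_2)],\ C_1\delta a(n)\big)\Big)\ge c_1.\]
\end{proposition}

\begin{proof}
We treat $i=1$; the other case is identical. Put $e=e_1$, $v=u_2$ and $\eta=\delta a(n)$. Then $\delta n^\kappa\le\eta$ and $\eta=o(n)$. By \eqref{regular}, we can take $\theta<1/100$ so small that
\begin{equation}\label{small}
a(60\theta n)\le\eta/20.
\end{equation}

\textbf{First step:} We find a thin corridor with probability at least $1/2$.

Apply Lemma~\ref{skeleton} with $W=\eps n$, where $\eps<\theta/10$ will be chosen in terms of $\theta$. A swerve has $\|\Delta x\|\le Cn$, $u_2(\Delta x)\le-\eps n$ and $\ell(\Delta x)\ge\Delta t-6\eta$. By \eqref{extreme} and compactness, it satisfies $\mu(\Delta x)\ge\Delta t+c_\eps n$ for large $n$, with $c_\eps>0$. By Lemma~\ref{speed}, the probability that a swerve starts in $Q$ tends to $0$.

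Sort the gains by their duration, with precision $\theta n$. We find that one of the following events has probability at least $c\theta^5$:
\begin{itemize}
\item[(a)] a run starts in $Q$; in this case we put $m'=m$;
\item[(b)] for a suitable deterministic $m'\in[0,m]$, a gain whose duration is within $\theta n$ of $m'$ starts in $Q$.
\end{itemize}
We fix such an event. It depends only on the marks in $\{|v|\le7W\}$. Its translates by the vectors $(y_j,\ell(y_j))$, where
\[y_j=[20jW(e_2-e_1)],\qquad0\le j\le\theta/(20\eps),\]
are therefore independent. These translations preserve $h$, and shift time by $O(1)$. We choose $\eps$ so small that at least one translate occurs with probability at least $3/4$.

With probability tending to $1$, every vertical segment of length $\log^3n$ in the region considered carries a death. On this event, the step has its first head within a time $\log^3n=o(\eta)$ of its start, and we cut it there. So, with probability at least $1/2$, there is an open path in $\{|h|\le7\eta,\ |v|\le2\theta n\}$ such that:
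\begin{itemize}
\item it starts at an arrow end in $\{|t|\le2\theta n,\ |h|\le2\theta\eta\}$;
\item it ends in $\{|t-m'|\le3\theta n\}$, with a lead at least $(1-\theta)\eta$ in case (b).
\end{itemize}

\textbf{Second step:} We enter and leave the corridor through the flat cone.

Translate the last event by $(y,\ell(y)+\eta/10)$, where $y=[20\theta n(e_1+e_2)]$, and set
\[z=[m'e_1+40\theta n(e_1+e_2)].\]
Let $(x',t')$ be a possible starting point of the translated path, and $x''$ a possible final site. Since $\ell(x)=t+h(x,t)$ and $\eta=o(n)$, the coordinates $u_1,u_2$ of both $x'$ and $z-x''$ lie between $10\theta n$ and $30\theta n$. So these two vectors belong to $\cC\cap\{\ell\le60\theta n\}$. Moreover $t'-\ell(x')\in[\eta/20,\eta/5]$.

Choose the latest starting point. By (R), \eqref{small} and Lemma~\ref{delay}(iii), it is joined to $(0,0)$ with conditional probability at least $c$, within the bounds given by that lemma. Next, stop at the first time when an open path from $(0,0)$, obeying these bounds and those of the corridor, reaches the set of possible endpoints. From there, the strong Markov property and Lemma~\ref{delay}(iii) lead to $z$ with conditional probability at least $c$, the lead decreasing by $\eta/20$.

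We have obtained constants $c_1$ and $C_1\ge1$, which do not depend on $\delta$ or $\theta$, with the following property. With probability at least $c_1$, an open path joins $(0,0)$ to the site $z$ while staying in $\{|h|\le C_1\eta\}$ and in
\[D=B_{C_1n}\cap\{|v|\le C_1\theta n\}.\]
In case (b), it arrives with a lead at least $\eta/2$. In case (a), this is the desired conclusion.

\medskip
\textbf{Third step:} Case (b) is impossible.

In case (b), apply Proposition~\ref{nogain} at size $C_1n$, with $p=c_1$, $g=\eta/2$, $s=C_1\eta$ and the vector $[3C_1\theta n(e_1+e_2)]$. Its hypotheses hold for any fixed $N\ge\max(2,c_1^{-2})$, once $\theta$ is small and $n$ is large. With \eqref{regular}, it gives
\[\frac\eta2\le C\Big(\frac{(14C_1N\theta)^\kappa}{\delta}\,\eta+\log^3n\Big)\log N+\frac{CC_1}{N}\,\eta.\]
Fix $N$ so that the last term is at most $\eta/8$; this choice depends on neither $\delta$ nor $\theta$. For $\theta$ small and $n$ large, the first term is at most $\eta/4$, a contradiction.
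\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n$ be large and satisfy \eqref{regular}. We show that
\begin{equation}\label{half}
\P\big(\cL(x,a(n)/2)\big)\ge\rho/2\quad\text{for all }x\in\cC\text{ with }\ell(x)\le n.
\end{equation}
Since $\lceil a(n)/2\rceil<a(n)$, this contradicts the definition of $a(n)$.

Define $\delta_0$ by $(2\delta_0)^\kappa=1/2$. If $\ell(x)\le\delta_0n$, then \eqref{half} follows from \eqref{regular}. Otherwise, both coordinates of $x$ are at least $\delta_0n/4$. Let $\delta\in(0,1)$, and take $\theta$ small enough for Proposition~\ref{corridor} and \eqref{small} to hold, with $101\theta\le\delta_0/4$. For $i=1,2$, put
\[m_i=u_i(x)-100\theta n\in[\theta n,n],\qquad z_i=[m_ie_i+40\theta n(e_1+e_2)].\]
The vector $x-z_1-z_2=20\theta n(e_1+e_2)+O(1)$ lies in $\cC\cap\{\ell\le60\theta n\}$. Go from the origin to $z_1$, then to $z_1+z_2$, then to $x$. Proposition~\ref{corridor}, \eqref{small} and the strong Markov property give
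\[\P\big(\cL(x,(2C_1+1)\delta a(n))\big)\ge c_1^2\rho/2.\]
Now apply Lemma~\ref{delay}(ii) with a large constant $j$. There is $C_2\ge1$, independent of $\delta$ and $\theta$, such that $\Pb(\cL(x,C_2\delta a(n)))\ge1/2$ for large $n$. The choice $\delta=1/(2C_2)$ gives \eqref{half}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{straight}]
Let $\eps'>0$. By (D1), (D3) and Lemma~\ref{speed}, with $\Pb$-probability tending to $1$, every site $y$ on an open path from $(0,0)$ to $(x,t(x))$ satisfies
\[\mu(y)+\mu(x-y)\le t(x)+2\eps'\|x\|\le\mu(x)+3\eps'\|x\|.\]
By Theorem~\ref{main}, the equality $\mu(y)+\mu(x-y)=\mu(x)$ holds only for $y\in[0,x]$. By homogeneity and compactness, if $\eps'$ is small enough, the inequality above forces $y$ to lie within distance $\eps\|x\|$ of this segment.
\end{proof}

\begin{thebibliography}{ADH17}

\bibitem[ADH17]{ADH17} A.~Auffinger, M.~Damron and J.~Hanson.
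\emph{50 years of first-passage percolation}. University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem[AKN87]{AKN87} M.~Aizenman, H.~Kesten and C.~M. Newman.
Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 505--531, 1987.

\bibitem[Ale97]{Ale97} K.~S. Alexander.
Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 30--55, 1997.

\bibitem[BG90]{BG90} C.~Bezuidenhout and G.~Grimmett.
The critical contact process dies out. \emph{Ann. Probab.} 18, 1462--1482, 1990.

\bibitem[Des14]{Des14} A.~Deshayes.
The contact process with aging. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 11, 2014.

\bibitem[DG82]{DG82} R.~Durrett and D.~Griffeath.
Contact processes in several dimensions. \emph{Z. Wahrsch. Verw. Gebiete} 59, 535--552, 1982.

\bibitem[DL81]{DL81} R.~Durrett and T.~M. Liggett.
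The shape of the limit set in Richardson's growth model. \emph{Ann. Probab.} 9, 186--193, 1981.

\bibitem[Dur91]{Dur91} R.~Durrett.
The contact process, 1972--1989. In \emph{Mathematics of random media}, Lectures in Appl. Math. 27, Amer. Math. Soc., 1991.

\bibitem[Fen26]{Fen26} Y.~Feng.
Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674, 2026.

\bibitem[GM12]{GM12} O.~Garet and R.~Marchand.
Asymptotic shape for the contact process in random environment. \emph{Ann. Appl. Probab.} 22, 1362--1410, 2012.

\bibitem[Har74]{Har74} T.~E. Harris.
Contact interactions on a lattice. \emph{Ann. Probab.} 2, 969--988, 1974.

\bibitem[HM95]{HM95} O.~H\"aggstr\"om and R.~Meester.
Asymptotic shapes for stationary first passage percolation. \emph{Ann. Probab.} 23, 1511--1522, 1995.

\bibitem[Kro99]{Kro99} S.~M. Krone.
The two-stage contact process. \emph{Ann. Appl. Probab.} 9, 331--351, 1999.

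\bibitem[LP17]{LP17} G.~Last and M.~Penrose.
\emph{Lectures on the Poisson process}. Cambridge University Press, 2017.

\bibitem[NP95]{NP95} C.~M. Newman and M.~S.~T. Piza.
Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 977--1005, 1995.

\bibitem[Ope26]{Ope26} OpenAI.
Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, \texttt{github.com/openai/math}, September 2026.

\end{thebibliography}

\end{document}
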